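\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}_M}
\newcommand{\T}{\mathrm{T}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Av}{\mathrm{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathsf{val}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\pay}{\mathsf{pay}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
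\newcommand{\qf}[2]{\langle #1\rangle_{#2}}

\title{On Approximability of Satisfiable $3$-CSPs: A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhangale, Khot and Minzer showed that for every mildly symmetric family of
$3$-ary predicates, a hybrid of semidefinite programming and Gaussian
elimination is matched by a dictator vs.\ quasirandom test with perfect
completeness. We give a short, self-contained proof of this theorem.

The original argument uses a difficult inverse theorem for $3$-wise correlations
as a black box. We prove the required inverse theorem from scratch, with
polynomial bounds, by contracting a function against a random product vector on
a random set of coordinates. The regularity lemma then follows by projected
gradient descent, and the mixed invariance principle by one Fourier expansion.
The only substantial results we quote are hypercontractivity and the invariance
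principle of Mossel, O'Donnell and Oleszkiewicz.
\end{abstract}

\section{Introduction}

\subsection{Constraint Satisfaction Problems}
Fix an alphabet $\Sigma$ of size $q\ge2$ and a family $\calP$ of predicates
$P\colon\Sigma^3\to\{0,1\}$. An instance $\Upsilon=(\mathcal V,\mathcal C)$ of
$\calP$-CSP has a set of variables $\mathcal V$ and a list of constraints
$\mathcal C$, with positive weights summing to $1$. A constraint $C$ applies a
predicate $P_C\in\calP$ to three distinct variables. The value $\val(\Upsilon)$
is the largest weight that an assignment $\mathcal V\to\Sigma$ can satisfy.

Raghavendra~\cite{Rag} turned integrality gaps of a semidefinite program into
dictatorship tests. His test adds noise to the queries, and so it loses perfect
completeness. Without the noise, high-degree functions coming from Abelian groups
affect the test, and a matching algorithm has to solve linear equations as well.
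Bhangale, Khot and Minzer~\cite{BKM5} obtained such a match for the following
predicates.

\begin{definition}\label{def:symm}
A \emph{$\Z$-embedding} of $A\subseteq\Sigma^3$ is a triple of maps
$\sigma_1,\sigma_2,\sigma_3\colon\Sigma\to\Z$, not all constant, with
$\sigma_1(x)+\sigma_2(y)+\sigma_3(z)=0$ on $A$. The family $\calP$ is
\emph{mildly symmetric} if there are maps $\pi_1,\dots,\pi_\ell\colon\Sigma\to\Sigma$
with the following property. Whenever $(x,y,z)$ satisfies $P\in\calP$, the orbit
$\{(\pi_i(x),\pi_i(y),\pi_i(z))\}_{i\in[\ell]}$ lies in $P^{-1}(1)$ and has no
$\Z$-embedding.\footnote{The orbit of a triple with two equal entries has a
$\Z$-embedding. A constraint with a repeated variable would therefore be
unsatisfiable, and could be rejected at once.}
\end{definition}

\subsection{Our Main Result}
We give a new proof of the main theorem of~\cite{BKM5}.

\begin{theorem}\label{thm:main}
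Let $\calP$ be mildly symmetric, with at least one satisfiable predicate. There
is a constant $\alpha_{\calP}$ for which both of the following hold.
\begin{enumerate}
\item Hardness: for every $\eps>0$, some dictator vs.\ quasirandom test whose
checks come from $\calP$ has completeness $1$ and soundness at most
$\alpha_{\calP}+\eps$.
\item Algorithm: a polynomial-time algorithm accepts all satisfiable instances
of $\calP$-CSP and rejects all instances of value less than $\alpha_{\calP}$.
\end{enumerate}
\end{theorem}

We read the statement as it is proved in~\cite{BKM5}. Semidefinite programs are
treated as exactly solvable in polynomial time \cite[Section~7.1]{BKM5}. The
threshold is an infimum, so the inequality in the second item is strict. (It is
written there as ``at most'', and proved in the strict form
\cite[Section~7.4]{BKM5}.) The test is constructed in the same way as theirs, and
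every function covered by their soundness analysis is quasirandom in our sense;
see Definition~\ref{def:quasi} and Remark~\ref{rem:compare}.

The deepest ingredient of~\cite{BKM5} is the inverse theorem of~\cite{BKM4}. We
prove it directly, in the form below. Let $M=M(q)$ be the integer from
Fact~\ref{fact:emb}, and let $\U$ be the group of $M$-th roots of unity. For a
finite set $A$, a \emph{character} on $A^n$ is a function
$\chi(x)=\prod_i\chi_i(x_i)$ with $\chi_i\colon A\to\U$.

\begin{theorem}\label{thm:inverse}
Let $\mu$ be a distribution on $\Sigma^3$ whose support has no $\Z$-embedding.
For every $\eps\in(0,1)$ there is $\delta=\Omega_\mu(\eps^{O_\mu(1)})$ such that
the following holds for all $n$. If $f,g,h\colon\Sigma^n\to\C$ are $1$-bounded and
\[
\Big|\E_{(x,y,z)\sim\mu^{n}}f(x)g(y)h(z)\Big|\ge\eps,
\]
then there are a character $\chi$ and a function $L$ of degree at most $1/\delta$
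with $\|L\|_2\le1$ and $\ip{f}{\chi L}\ge\delta$. Here norms and inner products
refer to the first marginal of $\mu^n$.
\end{theorem}

\subsection{Related Work}
To our knowledge, the only earlier proof of Theorem~\ref{thm:main} is the one
in~\cite{BKM5}, which builds on~\cite{BKM4}; see~\cite{Min} for a survey. The
hybrid algorithm, the notion of quasirandomness and the mixed invariance
principle are due to~\cite{BKM5}, and the test goes back to~\cite{Rag,BKM1}. We
present the algorithm as a pruning procedure in the style of~\cite{CZ}. Our
regularity argument is the boosting argument of~\cite{TTV}, and the notion of rank
that we use is called soft-rank in~\cite{BKLMcount}.

The closest work to our proof of Theorem~\ref{thm:inverse} is that of Bhangale,
Khot, Liu and Minzer~\cite{BKLM6}, who treat all pairwise connected distributions.
The idea of swapping coordinates between two copies of $f$ is theirs, and
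inequality~\eqref{eq:restricted} below is their reduction to the swap norm, with
a shorter proof. They continue with an increment argument and a restriction
inverse theorem, and obtain doubly exponential bounds.
Lemmas~\ref{lem:swap}, \ref{lem:local} and~\ref{lem:global} replace these steps.
They use only pairwise connectivity, and their bounds are polynomial.

The swap projection is the product test of Harrow and Montanaro, who also
interpret it as an average over product vectors~\cite{HM}; see~\cite{BJW,BHN}
for recent work on this test. Conditioning on a random set of coordinates to
simplify the others is a familiar idea in direct product testing~\cite{IKW} and
in product-state approximations~\cite{BH}. The last step of our inverse theorem
combines the passage to a dual function, called stashing in~\cite{Man}, with the
tensorization of a spectral bound, as in~\cite{Mos}.

\paragraph{Organization:} Section~\ref{sec:tech} outlines the argument and
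Section~\ref{sec:prelim} collects the standard tools. Sections~\ref{sec:inverse},
\ref{sec:reg} and~\ref{sec:mixed} prove the inverse theorem, the regularity lemma
and the mixed invariance principle. Section~\ref{sec:main} deduces
Theorem~\ref{thm:main}.

\section{Techniques}\label{sec:tech}

\subsection{Finding a Product Function}
Cauchy--Schwarz and hypercontractivity show that if $f$ takes part in a noticeable
correlation, then $f\otimes f$ has a noticeable projection onto the functions that
are symmetric in each coordinate of a random set $S$. We view this projection in
two ways. As a conditioning, it says that no coordinate of $S$ is antisymmetric.
Since $S$ is random, only $O(1)$ coordinates outside $S$ are then antisymmetric on
average. As an operator, it is an average of projections onto vectors
$\phi\otimes\phi$, where $\phi$ is a product vector on $S$. The conditioned pair
is therefore a mixture of tensor squares $f_\phi\otimes f_\phi$, where $f_\phi$ is
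the contraction of $f$ against $\phi$.

Hence a typical $f_\phi\otimes f_\phi$ has $O(1)$ antisymmetric coordinates in
expectation. For such a function, a nearby product vector can be read off one
coordinate at a time. A third copy of $f$ shows that this product vector is
relevant to $f$ itself.

\subsection{Regularity and Rounding}
In~\cite{BKM5}, a function is approximated by a sum $\sum\chi L$ of characters
times low-degree functions. Much of the work there goes into keeping this sum close
to a bounded function, by means of a conditioned noise operator. We use
approximations $\Phi(\chi_1L_1,\dots,\chi_kL_k)$, where $\Phi$ is a Lipschitz map
into the probability simplex. Projected gradient descent produces exactly this
form. Its values are distributions on $\Sigma$ whatever the inputs are, so it is
already a rounding function. We feed solutions of the linear system to the
$\chi_j$, and Gaussians from the semidefinite program to the $L_j$.

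\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.}
The random set $S\subseteq_pJ$ contains each element of $J$ independently with
probability $p$, and $\bar S=[n]\setminus S$. We write $e_a$ for the indicator
vector of $a$, and $\Delta\subseteq\R^\Sigma$ for the probability simplex. The
$j$-th \emph{marginal} of a vector indexed by $A\subseteq\Sigma^3$ is the vector
indexed by $\Sigma$ obtained by summing over the other two positions. A map $\Psi$
on $\C^m$ is \emph{Lipschitz} if $\|\Psi(t)-\Psi(t')\|_2\le\sum_j|t_j-t'_j|$. For
an operator $B$ we put $\qf{B}{F}=\ip{BF}{F}$. We use without comment that
$0\preceq B_i\preceq B_i'$ for all $i$ implies
$\bigotimes_iB_i\preceq\bigotimes_iB_i'$.

\subsection{Analysis over Product Spaces}
Let $\nu$ be a distribution with full support on a finite set $A$, and let
$f\in L_2(A^n,\nu^n)$. The function $f^{\le d}$ is the projection of $f$ onto the
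span of the functions of at most $d$ coordinates, and $f$ has degree at most $d$
if $f=f^{\le d}$. The operator $\Av_S$ averages over the coordinates in $S$. The
noise operator is $\T_{1-p}=\E_{S\subseteq_p[n]}\Av_S$, and the influences are
$I_i[f]=2\|f-\Av_{\{i\}}f\|_2^2$. By the Efron--Stein decomposition,
\[
\qf{\T_{1-p}}{f}\le\|f^{\le d}\|_2^2+(1-p)^d\|f\|_2^2,\qquad
\|f-\Av_Sf\|_2^2\le\sum_{i\in S}I_i[f],\qquad
\sum_iI_i[f]\le2\deg(f)\|f\|_2^2 .
\]
Hypercontractivity~\cite[Chapter~10]{OD} states that for every $\rho<1$ there is
$s\in(1,2)$, depending only on $\rho$ and $\nu$, with $\|\T_\rho f\|_2\le\|f\|_s$.
Take $\rho=\sqrt{1-p}$ and interpolate between $L_1$ and $L_2$. For every
$p\in(0,1)$ this gives $\theta=\theta(p,\nu)\in(0,1)$ such that
\begin{equation}\label{eq:hyper}
\qf{\T_{1-p}}{f}\le\|f\|_1^{2\theta}\|f\|_2^{2(1-\theta)} .
\end{equation}

\subsection{The Invariance Principle}
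We extend a function $L\colon A^n\to\C$ multilinearly to $(\R^A)^n$, by
$L(Y)=\sum_xL(x)\prod_iY_i(x_i)$. The \emph{Gaussian analog} of $\nu^n$ is
$Y=(Y_1,\dots,Y_n)$, where the $Y_i$ are independent Gaussian vectors with the
mean and covariance of $e_a$, $a\sim\nu$. Thus $L(Y)$ is obtained by expanding $L$
in a real orthonormal product basis and replacing the nonconstant one-coordinate
basis functions by independent standard Gaussians.

\begin{theorem}[\cite{MOO}; for Lipschitz test functions of several polynomials,
{\cite[Section~3]{IM}}]\label{thm:moo}
For all $\nu,m,d$ and $\eta>0$ there is $\tau>0$ such that the following holds.
Let $L=(L_1,\dots,L_m)$, where each $L_j$ has degree and $2$-norm at most $d$ and
all influences at most $\tau$. Then every Lipschitz $\Psi\colon\C^m\to\C$ satisfies
$|\E_{x\sim\nu^n}\Psi(L(x))-\E_Y\Psi(L(Y))|\le\eta$.
\end{theorem}

The complex case stated here follows from the real one by separating real and
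imaginary parts.

\subsection{Sets with No \texorpdfstring{$\Z$}{Z}-Embedding}
\begin{fact}\label{fact:emb}
There is a positive integer $M=M(q)$ such that every $A\subseteq\Sigma^3$ with no
$\Z$-embedding has the following properties.
\begin{enumerate}
\item The projection of $A$ to any two positions is a connected bipartite graph on
two copies of $\Sigma$.
\item For every position $j$ and all $a,a'\in\Sigma$, some vector in $\Z^A$ has
$j$-th marginal $M(e_a-e_{a'})$, while its other two marginals vanish.
\end{enumerate}
\end{fact}
\begin{proof}
If one of the graphs is disconnected, take the indicator of a component on one
side, its negative on the other, and $0$ in the third position. This is a
$\Z$-embedding.

For the second item, consider the vectors $(e_x,e_y,e_z)\in\mathbb Q^{3q}$ for
$(x,y,z)\in A$. By assumption, their orthogonal complement consists of the triples
of constant vectors whose constants sum to zero. So they span all triples of
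vectors with equal sums, including $(e_a-e_{a'},0,0)$ and its permutations. Let
$M$ clear the denominators for the finitely many choices of $A,j,a,a'$.
\end{proof}

\section{The Inverse Theorem}\label{sec:inverse}
In this section we prove Theorem~\ref{thm:inverse}. We write $\poly(\eps)$ for a
quantity $c\eps^K$, where $c,K>0$ depend only on $\mu$.

\subsection{Product Vectors and Swaps}
We work in $L_2(\Sigma^n,\nu^n)$, where $\nu$ has full support. A \emph{product
vector} on $S\subseteq[n]$ is a function $\phi=\prod_{i\in S}\phi_i(x_i)$ with
$\|\phi_i\|_2=1$ for all $i$. For $U\subseteq S$ we put
$\phi_U=\prod_{i\in U}\phi_i$. Split the input of $f$ as
$(u,w)\in\Sigma^S\times\Sigma^{\bar S}$ and define
\[
f_\phi(w)=\E_uf(u,w)\overline{\phi(u)},\qquad
\rho^f_S(u,u')=\E_wf(u,w)\overline{f(u',w)} .
\]
The kernel $\rho^f_S$ defines a positive semidefinite operator on $L_2(\Sigma^S)$.
It has trace $\|f\|_2^2$, and $\qf{\rho_S^f}{\phi}=\|f_\phi\|_2^2$. We also let it
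act on functions of more coordinates, through the coordinates in $S$.

On functions of two strings, let $\X_U$ exchange the two strings in the
coordinates of $U$. Expanding the definitions gives
\begin{equation}\label{eq:swaptrick}
\qf{\X_U}{g\otimes f}=\qf{\rho_U^f}{g}=\tr(\rho^f_U\rho^g_U).
\end{equation}
The operators $\Pi_i=\frac12(\mathrm I+\X_{\{i\}})$ are commuting orthogonal
projections. Let $\Pi_S=\prod_{i\in S}\Pi_i$, and let
$N_J=\sum_{i\in J}(\mathrm I-\Pi_i)$ count the antisymmetric coordinates in $J$.
Then
\[
\E_{S\subseteq_pJ}\Pi_S=\E_{U\subseteq_{p/2}J}\X_U=(1-p)^{N_J}.
\]
With $N=N_{[n]}$, we define the \emph{swap stability} $W_p$ and the \emph{energy}
$\En$ by
\[
W_p(f)=\qf{(1-p)^N}{f\otimes f},\qquad
\En(g)=\qf{N_J}{g\otimes g}\,/\,\|g\|_2^4 ,
\]
where $J$ is the set of coordinates on which $g$ is defined, and $\En(0)=0$.

Let $\phi_i$ be a uniformly random unit vector of $L_2(\Sigma,\nu)\cong\C^q$. By
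Schur's lemma, the projection onto $\phi_i\otimes\phi_i$ has expectation
$\Pi_i/\binom{q+1}2$. Taking products, we get a finite measure $m_S$ on the
product vectors on $S$ with
\begin{equation}\label{eq:schur}
\Pi_S=\int\big(\text{projection onto }\phi\otimes\phi\big)\,dm_S(\phi).
\end{equation}
So $\qf{\Pi_SB}{f\otimes f}=\int\qf{B}{f_\phi\otimes f_\phi}\,dm_S(\phi)$ for every
operator $B$ that acts on the coordinates in $\bar S$. Note also that each single
projection in~\eqref{eq:schur} is $\preceq\Pi_S$.

\begin{fact}\label{fact:energy}\leavevmode
\begin{enumerate}
\item If $\|f\|_2\le1$, then
$\E_{S\subseteq_p[n]}\qf{\Pi_SN_{\bar S}}{f\otimes f}\le1/p$.
\item For every unit vector $g$ on a set of coordinates $J$ there is a product
vector $\psi$ on $J$ such that
$\E_{U\subseteq_rJ}\|g-\psi_U\otimes g_{\psi_U}\|_2^2\le2r\En(g)$ for all
$r\in[0,1]$.
\end{enumerate}
\end{fact}
\begin{proof}
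We have $\Pi_SN_{\bar S}=\Pi_SN$, whose average is $N(1-p)^N$. The first item
follows because $k(1-p)^k\le1/p$ for all $k\ge0$.

For the second, let $\psi_i$ be a top unit eigenvector of $\rho^g_{\{i\}}$, with
eigenvalue $\lambda_i$. By~\eqref{eq:swaptrick},
\[
1-\lambda_i\le1-\tr\big((\rho^g_{\{i\}})^2\big)=2\qf{\mathrm I-\Pi_i}{g\otimes g}.
\]
The maps $g\mapsto\psi_i\otimes g_{\psi_i}$ are commuting orthogonal projections,
so $\|g-\psi_U\otimes g_{\psi_U}\|_2^2\le\sum_{i\in U}(1-\lambda_i)$. Now average
over $U$.
\end{proof}

\subsection{From Correlation to Swap Stability}
\begin{lemma}\label{lem:swap}
Under the hypothesis of Theorem~\ref{thm:inverse}, we have $W_p(f)\ge\poly(\eps)$
for some $p=p(\mu)\in(0,1/2)$. Here $\nu$ is the first marginal of $\mu$.
\end{lemma}
\begin{proof}
Let $B_y$ be the Markov operator on $L_2(\Sigma,\nu)$ that samples $y$ given $x$,
and then a new $x'$ given $y$. Define $B_z$ similarly. Both are positive
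semidefinite, and by Fact~\ref{fact:emb} both have a spectral gap. Hence
$B_y,B_z\preceq\T_{1-2p}$ for some $p\in(0,1/2)$.

Fix $U\subseteq[n]$. For reversible Markov operators $B$ on $\Sigma^U$ and $B'$ on
$\Sigma^{\bar U}$, put
\[
\square_U(B,B')=\E\Big[f(u,w)\,\overline{f(u',w)}\;\overline{f(u,w')}\,f(u',w')\Big],
\]
where $(u,u')$ is a stationary step of $B$ and $(w,w')$ is an independent
stationary step of $B'$. With $G(w)=f(u,w)\overline{f(u',w)}$, this equals
$\E_{u,u'}\qf{B'}{G}$. So $\square_U$ is monotone in $B'$ with respect to
$\preceq$, and by symmetry it is also monotone in $B$.

Let $\omega=(x,y,z)\sim\mu^n$. The factor $g(y)$ is determined by
$(y_U,\omega_{\bar U})$. Cauchy--Schwarz therefore gives
\[
\eps^2\le\E\Big[f(x_U,x_{\bar U})\overline{f(x'_U,x_{\bar U})}\cdot
h(z_U,z_{\bar U})\overline{h(z'_U,z_{\bar U})}\Big],
\]
where $\omega_U$ and $\omega'_U$ are conditionally independent copies given $y_U$.
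The two factors involving $h$ are determined by $(\omega_U,\omega_U',z_{\bar U})$.
A second application of Cauchy--Schwarz, and then monotonicity, give
\[
\eps^4\le\square_U\big(B_y^{\otimes U},B_z^{\otimes\bar U}\big)
\le\square_U(\T_{1-2p},\T_{1-2p}).
\]
On the right, a set $I\subseteq_{2p}[n]$ is resampled, while the other coordinates
keep a common value $\xi\sim\nu^{\bar I}$. Let $f^\xi$ be the restriction of $f$
obtained by fixing $\xi$. Given $I$ and $\xi$, the expectation is
$\qf{\X_{U\cap I}}{f^\xi\otimes f^\xi}$. Averaging over a uniformly random $U$
yields
\begin{equation}\label{eq:restricted}
\eps^4\le\E_{I,\xi}\qf{\Pi_I}{f^\xi\otimes f^\xi}.
\end{equation}

It remains to remove the restriction. Let $S\subseteq_{1/2}I$, so that
$\Pi_I\preceq\Pi_S$. Then $S\subseteq_p[n]$, and given $S$ we have
$I\setminus S\subseteq_{p'}\bar S$ with $p'=p/(1-p)$. Observe that
$\|(f^\xi)_\phi\|_2^2=(\Av_{I\setminus S}|f_\phi|^2)(\xi)$. We apply
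\eqref{eq:schur}, then~\eqref{eq:hyper} to the function $|f_\phi|^2$, and then
H\"older's inequality:
\begin{align*}
\eps^4&\le\E_{S,I,\xi}\int\|(f^\xi)_\phi\|_2^4\,dm_S
=\E_S\int\qf{\T_{1-p'}}{|f_\phi|^2}\,dm_S\\
&\le\Big(\E_S\int\|f_\phi\|_2^4\,dm_S\Big)^{\theta}
\Big(\E_S\int\|f_\phi\|_4^4\,dm_S\Big)^{1-\theta}.
\end{align*}
By~\eqref{eq:schur}, the first bracket equals $W_p(f)$. The second is at most $1$,
because for every $w\in\Sigma^{\bar S}$ we have
$\int|f_\phi(w)|^4dm_S=\qf{\Pi_S}{f(\cdot,w)\otimes f(\cdot,w)}\le1$. Hence
$W_p(f)\ge\eps^{4/\theta}$.
\end{proof}

\subsection{From Swap Stability to a Product Function}
Let $\Lambda(U)$ be the maximum of $\|f_\phi\|_2^2$ over the product vectors
$\phi$ on $U$.

\begin{lemma}\label{lem:local}
Suppose that $\|f\|_2\le1$ and $W_p(f)\ge\beta>0$, where $p\in(0,1/2)$. Then for
$s=(1-p)p\beta^4/8$ we have $\E_{U\subseteq_s[n]}\Lambda(U)\ge\beta^4/4$.
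\end{lemma}
\begin{proof}
Put $D_J=(1-p)^{N_J}$, $D=D_{[n]}$ and $F=f\otimes f\otimes f$. Superscripts
indicate the two copies on which an operator acts. We bound the average of
\[
Z_S=\qf{\Pi_S^{12}D_{\bar S}^{23}}{F}
\]
over $S\subseteq_p[n]$ from both sides.

\paragraph{The lower bound:}
the operators $\Pi_S^{12}$ and $D^{23}_{\bar S}$ act on disjoint coordinates, so
their product lies between $0$ and $\mathrm I$. Since $D_S^{23}$ is a contraction
and $\|F\|_2\le1$,
\[
Z_S\ge\|D^{23}_{\bar S}\Pi_S^{12}F\|_2^2\ge\|D^{23}\Pi_S^{12}F\|_2^2
\ge|\ip{\Pi_S^{12}F}{D^{23}F}|^2 .
\]
By convexity, $\E_SZ_S\ge|\ip{D^{12}F}{D^{23}F}|^2$. The function
$H=D(f\otimes f)$ is symmetric in its two arguments, and so
\[
\ip{D^{12}F}{D^{23}F}=\E_{x'}\Big|\E_xH(x,x')\overline{f(x)}\Big|^2
\ge|\ip{H}{f\otimes f}|^2\ge\beta^2 .
\]
Thus $\E_SZ_S\ge\beta^4$.

\paragraph{The upper bound:}
let $r=p\beta^4/8$, so that
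$D_{\bar S}\preceq(1-2r)^{N_{\bar S}}=\E_{U\subseteq_r\bar S}\X_U$. Let $g$ be a
unit vector on $\bar S$, and take $\psi$ from Fact~\ref{fact:energy}. Use
\eqref{eq:swaptrick}, and split $g$ into $\psi_U\otimes g_{\psi_U}$ and the
remainder. As $\rho_U^f\preceq\mathrm I$,
\[
\qf{\X_U}{g\otimes f}=\|(\rho_U^f)^{1/2}g\|_2^2
\le2\|f_{\psi_U}\|_2^2+2\|g-\psi_U\otimes g_{\psi_U}\|_2^2 .
\]
Therefore $\qf{D_{\bar S}}{g\otimes f}\le2\E_{U\subseteq_r\bar S}\Lambda(U)+4r\En(g)$.
Apply this to $g=f_\phi/\|f_\phi\|_2$ whenever $f_\phi\ne0$. By~\eqref{eq:schur},
\begin{align*}
Z_S=\int\|f_\phi\|_2^2\,\qf{D_{\bar S}}{f_\phi\otimes f}\,dm_S
&\le\int\|f_\phi\|_2^4\Big(2\E_{U\subseteq_r\bar S}\Lambda(U)+4r\En(f_\phi)\Big)dm_S\\
&\le2\E_{U\subseteq_r\bar S}\Lambda(U)+4r\qf{\Pi_SN_{\bar S}}{f\otimes f}.
\end{align*}
When $S\subseteq_p[n]$, the set $U$ is distributed as $U\subseteq_s[n]$. So the
lower bound and Fact~\ref{fact:energy} give
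$\beta^4\le2\E_U\Lambda(U)+4r/p=2\E_U\Lambda(U)+\beta^4/2$.
\end{proof}

We now use Fact~\ref{fact:energy} once more, to pass from a product vector on a
sparse set to a product vector on all coordinates.

\begin{lemma}\label{lem:global}
Suppose that $f$ is $1$-bounded and $W_p(f)\ge\beta>0$, with $p=p(\mu)$ as above.
Then there are $t=\poly(\beta)$ and a product vector $Q$ on $[n]$, with
$|Q_i|\equiv1$ for all $i$, such that
$\E_{S\subseteq_t[n]}\|f_{Q_S}\|_2^2\ge\poly(\beta)$.
\end{lemma}
\begin{proof}
Take $s$ from Lemma~\ref{lem:local} and let $\lambda=\beta^4/4$. For each $U$,
choose a product vector $\phi$ attaining $\Lambda(U)$, and let $h_U=f_\phi$. The
projection onto $\phi\otimes\phi$ is $\preceq\Pi_U$, so
\[
\Lambda(U)^2\En(h_U)=\qf{N_{\bar U}}{h_U\otimes h_U}\le\qf{\Pi_UN_{\bar U}}{f\otimes f}.
\]
By Fact~\ref{fact:energy} and Lemma~\ref{lem:local},
\[
\E_{U\subseteq_s[n]}\Big[\Lambda(U)^2\big(1-\tfrac12s\lambda^2\En(h_U)\big)\Big]
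\ge\lambda^2/2 .
\]
Fix $U$ for which the expression in brackets is at least $\lambda^2/2$. The unit
vector $g=\phi\otimes h_U/\|h_U\|_2$ is defined on all of $[n]$, and it satisfies
\[
\ip fg=\sqrt{\Lambda(U)}\ge\lambda/2,\qquad\En(g)=\En(h_U)\le2/(s\lambda^2).
\]
Let $\psi$ be the product vector that Fact~\ref{fact:energy} gives for $g$. We have
$\|f_{\psi_S}\|_2\ge|\ip{f}{\psi_S\otimes g_{\psi_S}}|$. Hence, for every
$t\le t_0:=s\lambda^4/64$,
\begin{equation}\label{eq:psi}
\E_{S\subseteq_t[n]}\|f_{\psi_S}\|_2\ge\lambda/2-\sqrt{2t\En(g)}\ge\lambda/4 .
\end{equation}

It remains to make $\psi$ unimodular. Let $\kappa=\sum_i(1-\|\psi_i\|_1)$. Since
$f$ is $1$-bounded, $\|f_{\psi_S}\|_2\le\prod_{i\in S}\|\psi_i\|_1$. So
\eqref{eq:psi} at $t_0$ gives $\lambda/4\le e^{-t_0\kappa}$, and thus
$\kappa\le4/(\lambda t_0)$. Put $Q_i=\psi_i/|\psi_i|$, with value $1$ where $\psi_i$
vanishes. For $t=t_0\lambda^3/512$ we get
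\[
\E_{S\subseteq_t[n]}\|\psi_S-Q_S\|_2^2
=2-2\E_S\prod_{i\in S}\|\psi_i\|_1\le2t\kappa\le\lambda^2/64 .
\]
Together with~\eqref{eq:psi}, this gives $\E_S\|f_{Q_S}\|_2\ge\lambda/8$, and we
square.
\end{proof}

\subsection{From a Product Function to a Character}
The next lemma concerns a single coordinate $(x,y,z)\sim\mu$. It is the only step
of this section that needs more than the first item of Fact~\ref{fact:emb}.

\begin{lemma}\label{lem:one}
There is $c=c(\mu)\in(0,1)$ with the following property. For every
$Q\colon\Sigma\to\C$ with $|Q|\equiv1$ there is $\chi\colon\Sigma\to\U$ such that
all $a\colon\Sigma\to\C$ satisfy
\[
\big\|\E[a(x)Q(y)\mid z]\big\|_2^2\le\|a\|_2^2-c\operatorname{Var}(a\overline\chi)
=\qf{\T_{1-c}}{a\overline\chi}.
\]
\end{lemma}
\begin{proof}
All implicit constants depend only on $\mu$. Define the seminorm
\[
\err(a)=\min_{b\colon\Sigma\to\C}\ \max_{(x,y,z)\in\supp(\mu)}|a(x)Q(y)-b(z)| .
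\]
Then $\|a\|_2^2-\|\E[aQ\mid z]\|_2^2=\min_b\E|aQ-b|^2=\Omega(\err(a)^2)$. It
suffices to find $\chi$ such that, for every $a$, the function $a\overline\chi$ is
pointwise within $O(\err(a))$ of a constant.

Let $a_0$ minimize $\err$ subject to $\|a_0\|_\infty=1$. Let $\gamma=\err(a_0)$,
attained by $b_0$. Then $\gamma\|a\|_\infty\le\err(a)$ for all $a$. If $\gamma$ is
bounded below by a constant, any $\chi$ works, so we assume that $\gamma$ is
sufficiently small.

The $(x,z)$-graph is connected, so $|a_0|=1+O(\gamma)$ and $|b_0|=1+O(\gamma)$
everywhere. Thus $a_0(x)Q(y)/b_0(z)=1+O(\gamma)$ on $\supp(\mu)$. Raise these
relations to the integer powers from Fact~\ref{fact:emb} and multiply them. The
values of $Q$ and $b_0$ cancel, leaving $(a_0(x)/a_0(x'))^M=1+O(\gamma)$ for all
$x,x'$. Fixing $x'$, we get $a_0=a_0(x')\chi+O(\gamma)$ for some
$\chi\colon\Sigma\to\U$.

Now take any $a$, and let $b$ attain $\err(a)$. On $\supp(\mu)$,
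\[
\frac{a(x)}{a_0(x)}-\frac{b(z)}{b_0(z)}=O(\err(a)+\gamma\|a\|_\infty)=O(\err(a)).
\]
By connectivity, $a/a_0$ is within $O(\err(a))$ of a constant. So is
$a\overline\chi=a_0(x')\cdot a/a_0+O(\gamma\|a\|_\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
The dual function $G(y)=\E[f(x)h(z)\mid y]$ is $1$-bounded, and
\[
\E\big[\overline{f(x)}\,G(y)\,\overline{h(z)}\big]=\|G\|_2^2\ge\eps^2 .
\]
Apply Lemmas~\ref{lem:swap} and~\ref{lem:global} to $G$, with the first two
positions exchanged. We get a unimodular product vector $Q$ and
$t,\delta'=\poly(\eps)$ with $\E_{S\subseteq_t[n]}\|G_{Q_S}\|_2^2\ge\delta'$.

Let $K_i$ be the operator $a\mapsto\E[a(x)\overline{Q_i(y)}\mid z]$ on one
coordinate. Let $\chi_i$ be given by Lemma~\ref{lem:one} for $\overline{Q_i}$, so
that $K_i^*K_i\preceq\chi_i\T_{1-c}\overline{\chi_i}$, and put
$\chi=\prod_i\chi_i$. We have
\[
G_{Q_S}=\E\big[f(x)\overline{Q_S(y_S)}h(z)\mid y_{\bar S}\big].
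\]
Condition first on $(z_S,x_{\bar S},y_{\bar S},z_{\bar S})$, which determines
$h(z)$. Since $|h|\le1$, this gives
\[
\|G_{Q_S}\|_2^2\le\Big\|\Big(\bigotimes_{i\in S}K_i\Big)f\Big\|_2^2
\le\qf{\T_{1-c}^{\otimes S}}{f\overline\chi},
\]
where the operators act as the identity outside $S$. Averaging over $S$,
\[
\delta'\le\qf{\T_{1-ct}}{f\overline\chi}\le\|(f\overline\chi)^{\le d}\|_2^2+(1-ct)^d .
\]
Take $d=\lceil\ln(2/\delta')/(ct)\rceil$ and $L=(f\overline\chi)^{\le d}$. Then
$\|L\|_2\le1$ and $\ip f{\chi L}=\|L\|_2^2\ge\delta'/2$.
\end{proof}

\section{The Regularity Lemma}\label{sec:reg}
Fix an instance $(\mathcal V,\mathcal C)$ in which every variable occurs. For each
constraint $C$, fix a distribution $\mu_C$ on $\Sigma^3$ whose support has no
$\Z$-embedding. We assume that all occurrences of a variable $v$ have the same
marginal $\mu_v$. For $f\colon\Sigma^n\to\C$, let $\|f\|_v$ be the supremum of
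\[
\Big|\E_{\mu_C^n}[f\cdot g\cdot h]\Big|
\]
over all constraints $C$ containing $v$ and all $1$-bounded $g,h$. Here $f$ is
evaluated at the position of $v$, and $g,h$ at the other two positions.

\begin{definition}
The \emph{weight} of a character $\prod_i\chi_i$ on $A^n$ is the number of
nonconstant factors $\chi_i$. Characters $\chi^{(1)},\dots,\chi^{(m)}$ have
\emph{rank at least $T$} if, for every $r\in\Z_M^m$, the character
$\chi^r=\prod_j(\chi^{(j)})^{r_j}$ has weight either $0$ or at least $T$.
\end{definition}

\begin{definition}\label{def:decomp}
Let $F\colon\Sigma^n\to\Sigma$, and let $f(x)=e_{F(x)}\in\Delta$. An
\emph{$(\eta,k,T,d)$-decomposition} of $F$ gives each variable $v$ a function
\[
\tilde f_v=\Phi_v(\chi_{v,1}L_{v,1},\dots,\chi_{v,k}L_{v,k}).
\]
Here $\Phi_v\colon\C^k\to\Delta$ is Lipschitz, the $\chi_{v,j}$ are characters, and
each $L_{v,j}\in L_2(\Sigma^n,\mu_v^n)$ has degree and $2$-norm at most $d$. We
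require:
\begin{enumerate}
\item For all $v\in\mathcal V$ and $a\in\Sigma$, the $a$-th components satisfy
$\|f_a-\tilde f_{v,a}\|_v\le\eta$.
\item For every constraint $C$, the $3k$ characters of its variables, viewed as
characters on $\supp(\mu_C)^n$, have rank at least $T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reg}
For every $\eta\in(0,1)$ there is $k$, and for every $T$ there is $d$, such that
for all $n$, every $F\colon\Sigma^n\to\Sigma$ has an $(\eta,k,T,d)$-decomposition.
\end{lemma}
\begin{proof}
Let $\delta\le1$ work in Theorem~\ref{thm:inverse} with $\eps=\eta$, for every
$\mu_C$ and every order of its positions. Let $\proj$ be the nearest-point map onto
$\Delta$. It does not increase distances.

Fix $v$, and start with the constant function $\tilde f=(1/q,\dots,1/q)$. As long
as $\|f_a-\tilde f_a\|_v>\eta$ for some $a$, Theorem~\ref{thm:inverse} gives $\chi$
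and $L$ with $\ip{f_a-\tilde f_a}{\chi L}\ge\delta$, and we update
\[
\tilde f\leftarrow\proj\big(\tilde f+\delta\operatorname{Re}(\chi L)\,e_a\big).
\]
As $f$ takes values in $\Delta$, each update lowers $\E_x\|f(x)-\tilde f(x)\|_2^2$
by at least $2\delta^2-\delta^2=\delta^2$. This quantity starts below $1$, so there
are at most $k=\lceil\delta^{-2}\rceil$ updates. The final $\tilde f$ is a
$\Delta$-valued Lipschitz function of the products $\chi L$ that were used. Padding
with $\chi=1$ and $L=0$, we obtain the first requirement with exactly $k$ terms.

For the second requirement, start with $J=\emptyset$. Suppose that for some $C$ and
$r\in\Z_M^{3k}$, the character $\chi^r$ on $\supp(\mu_C)^n$ has at least one but
fewer than $T$ nonconstant factors outside $J$. Add these coordinates to $J$, and
repeat. No pair $(C,r)$ is used twice, so at the end
$|J|\le T|\mathcal C|M^{3k}$. Now replace every pair $(\chi,L)$ by
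\[
\Big(\prod_{i\notin J}\chi_i,\ \ L\cdot\prod_{i\in J}\chi_i\Big).
\]
This changes neither $\chi L$ nor $\|L\|_2$, and it makes the rank at least $T$.
The degrees are at most $d=\lceil1/\delta\rceil+T|\mathcal C|M^{3k}$.
\end{proof}

\section{The Mixed Invariance Principle}\label{sec:mixed}
Let $\mu$ be a distribution with full support on a finite set $A$. The \emph{mixed
space} of $\mu^n$ consists of two independent parts. One is the Gaussian analog $Y$
of $\mu^n$. The other is $Z=(Z_1,\dots,Z_n)$, where the $Z_i$ are independent and
uniform among the vectors in $\Z_M^A$ whose entries sum to $1$. A character is
evaluated at $Z$ by
\[
\chi(Z)=\prod_i\prod_{a\in A}\chi_i(a)^{Z_i(a)} .
\]
This expression is multiplicative in $\chi$. If $\chi$ has weight $0$, then
$\chi(Z)$ equals the constant value of $\chi$. Otherwise $\chi_i(a)\ne\chi_i(a')$
for some $i,a,a'$. Adding $e_a-e_{a'}$ to $Z_i$ preserves the law of $Z$ and
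multiplies $\chi(Z)$ by $\chi_i(a)/\chi_i(a')\neq1$, so in this case $\E\chi(Z)=0$.

\begin{theorem}\label{thm:mixed}
For all $\mu,m$ and $\eta>0$ there is $T$, and for every $d$ there is $\tau>0$, such
that the following holds. Let $\chi^{(1)},\dots,\chi^{(m)}$ be characters on $A^n$
of rank at least $T$. Let $L_1,\dots,L_m$ have degree and $2$-norm at most $d$, and
all influences at most $\tau$. Then every Lipschitz $\Psi\colon\C^m\to[0,1]$
satisfies
\[
\Big|\E_{\omega\sim\mu^n}\Psi\Big(\big(\chi^{(j)}(\omega)L_j(\omega)\big)_{j}\Big)
-\E_{Z,Y}\Psi\Big(\big(\chi^{(j)}(Z)L_j(Y)\big)_{j}\Big)\Big|\le\eta .
\]
\end{theorem}
\begin{proof}
Expand $\Psi$ in a Fourier series over $\zeta\in\U^m$:
\[
\Psi(\zeta_1l_1,\dots,\zeta_ml_m)=\sum_{r\in\Z_M^m}\zeta^r\,\Psi_r(l),\qquad
\Psi_r(l)=\E_\zeta\Big[\overline{\zeta^r}\,\Psi(\zeta_1l_1,\dots,\zeta_ml_m)\Big].
\]
Each $\Psi_r$ is $1$-bounded and Lipschitz. Write $L=(L_1,\dots,L_m)$. It suffices
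to show for every $r$ that
\[
\Big|\E_\omega\big[\chi^r(\omega)\Psi_r(L(\omega))\big]
-\E_Z\chi^r(Z)\cdot\E_Y\Psi_r(L(Y))\Big|\le\eta/M^m .
\]
If $\chi^r$ has weight $0$, it is the same constant in both terms, and
Theorem~\ref{thm:moo} applies once $\tau$ is small.

Otherwise the second term vanishes, and there is a set $J$ of $T$ coordinates in
which the factors of $\chi^r$ are nonconstant. There are only finitely many
nonconstant maps $A\to\U$, so each of these factors has mean at most $1-c$ in
absolute value, for some $c=c(\mu,M)>0$. Replacing every $L_j$ by $\Av_JL_j$ changes
the first term by at most $m\sqrt{T\tau}$. After this replacement, $\Psi_r$ does
not depend on the coordinates in $J$. The first term is therefore at most
$(1-c)^T+m\sqrt{T\tau}$ in absolute value. Choose $T$ large and then $\tau$ small.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The Hybrid Algorithm}
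A \emph{family} $\mathcal A$ chooses a set $A_C\subseteq P_C^{-1}(1)$ for each
constraint $C$. It has two kinds of solutions. In both, the conditions are imposed
for every constraint $C$, with variables $(v_1,v_2,v_3)$.
\begin{itemize}
\item An \emph{SDP solution} consists of distributions $\mu_C$ on $A_C$, a real
unit vector $b_0$ and real vectors $b_{v,a}$. For all $j,j'\in[3]$ and
$a,a'\in\Sigma$, they satisfy
\[
\ip{b_{v_j,a}}{b_{v_{j'},a'}}=\Pr_{\omega\sim\mu_C}[\omega_j=a,\ \omega_{j'}=a'],
\qquad\ip{b_{v_j,a}}{b_0}=\Pr_{\omega\sim\mu_C}[\omega_j=a].
\]
\item A \emph{linear solution} consists of vectors $z_C\in\Z_M^{A_C}$ and
$z_v\in\Z_M^\Sigma$. The entries of $z_C$ sum to $1$, and the $j$-th marginal of
$z_C$ is $z_{v_j}$.
\end{itemize}
A triple $\omega\in A_C$ is \emph{attainable} if some SDP solution has
$\mu_C=e_\omega$ and some linear solution has $z_C=e_\omega$.

\paragraph{The algorithm:} start with $A_C=P_C^{-1}(1)$ for all $C$. Delete
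unattainable triples one at a time, until there are none. Accept if every $A_C$ is
nonempty.

\begin{lemma}\label{lem:alg}
The algorithm runs in polynomial time and accepts every satisfiable instance.
Whenever it accepts, the final family has the following properties.
\begin{enumerate}
\item No $A_C$ has a $\Z$-embedding.
\item Some SDP solution has $\supp(\mu_C)=A_C$ for all $C$.
\item In a uniformly random linear solution, each $z_C$ is uniform among the
vectors in $\Z_M^{A_C}$ whose entries sum to $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $q^3|\mathcal C|$ deletions. Each needs polynomially many
semidefinite programs and linear systems modulo $M$.

Call a family \emph{stable} if all of its triples are attainable. Enlarging a
family preserves attainability, so the algorithm never deletes a triple of a stable
family. Hence the final family $\mathcal A$ is stable and contains every stable
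family. A satisfying assignment gives a stable family of singletons, so satisfiable
instances are accepted.

Let $\pi$ be one of the maps in Definition~\ref{def:symm}. Push $\mu_C$, $z_C$ and
$z_v$ forward along $\pi$, and replace $b_{v,a}$ by $\sum_{\pi(a')=a}b_{v,a'}$. This
turns solutions for $\mathcal A$ into solutions for the family $\pi(\mathcal A)$.
So $\pi(\mathcal A)$ is stable, and it is contained in $\mathcal A$. A nonempty
$A_C$ thus contains a whole orbit, which proves the first item.

For the second item, take one witnessing SDP solution for each triple, and average
their distributions and Gram matrices. For the third, the linear solutions form a
coset of a subgroup, so $z_C$ is uniform on a coset. This coset contains
$e_\omega$ for every $\omega\in A_C$. The differences of these vectors generate all
vectors with sum $0$.
\end{proof}

We define
\[
\alpha_{\calP}=\inf\{\val(\Upsilon)\ :\ \text{the algorithm accepts }\Upsilon\}.
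\]
Lemma~\ref{lem:alg} then gives the second item of Theorem~\ref{thm:main}.

\subsection{The Dictatorship Test}
Fix an accepted instance $\Upsilon$, its final family, and the SDP solution from
Lemma~\ref{lem:alg}. The distributions $\mu_C$ fit the setting of
Section~\ref{sec:reg}, with $\mu_v(a)=\ip{b_{v,a}}{b_0}$. Given
$F\colon\Sigma^n\to\Sigma$, the test proceeds as follows.
\begin{enumerate}
\item Pick a constraint $C$ according to the weights, and then
$(x,y,z)\sim\mu_C^n$.
\item Accept if $P_C(F(x),F(y),F(z))=1$.
\end{enumerate}
Since $\mu_C$ is supported on $P_C^{-1}(1)$, every dictator $F(x)=x_i$ passes with
probability $1$.

\begin{definition}\label{def:quasi}
The function $F$ is \emph{$(\eta,k,T,d,\tau)$-quasirandom} if it has an
$(\eta,k,T,d)$-decomposition in which all influences of all the $L_{v,j}$ are at
most $\tau$.
\end{definition}

\begin{remark}\label{rem:compare}
The definition in~\cite[Section~7.5]{BKM5} imposes conditions of the same kind on
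the seminorm, the rank and the influences. There, each $f_a$ is approximated by a
sum of boundedly many terms $\chi L$, where $\chi$ comes from Abelian embeddings of
the $\mu_C$. By the second item of Fact~\ref{fact:emb}, such a $\chi$ is a
character in our sense, up to a constant factor. In the soundness analysis
of~\cite{BKM5}, these sums are taken to be $L_2$-approximations of a noised version
of $f$, which is $\Delta$-valued. Applying $\proj\circ\operatorname{Re}$ to the
vector of sums therefore moves it by at most the approximation error in $L_2$, and
hence in each $\|\cdot\|_v$. The result is a decomposition as in
Definition~\ref{def:decomp}, with the same characters and low-degree functions. So
the next theorem applies to every function that their analysis covers.
\end{remark}

\begin{theorem}\label{thm:sound}
For all $\eta>0$ and $k$ there is $T$, and for every $d$ there is $\tau>0$, such
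that for all $n$, every $(\eta,k,T,d,\tau)$-quasirandom function passes the test
with probability at most $\val(\Upsilon)+4q^3\eta$.
\end{theorem}
\begin{proof}
We use the decomposition to construct a random assignment. Independently for each
$i\in[n]$, sample a uniformly random linear solution $z^{(i)}$ and a standard
Gaussian vector $\gamma^{(i)}$. For each variable $v$, define $Z_v$ and $Y_v$ by
\[
Z_{v,i}=z_v^{(i)},\qquad
Y_{v,i}(a)=\mu_v(a)+\ip{b_{v,a}-\mu_v(a)b_0}{\gamma^{(i)}} .
\]
Then, independently for each $v$, draw its value from the distribution
\[
p_v=\Phi_v\big(\chi_{v,1}(Z_v)L_{v,1}(Y_v),\dots,\chi_{v,k}(Z_v)L_{v,k}(Y_v)\big)\in\Delta .
\]

Fix a constraint $C$ on $(v_1,v_2,v_3)$. For $p,p',p''\in\Delta$, let
\[
\pay(p,p',p'')=\sum_{(a,a',a'')\in P_C^{-1}(1)}p(a)p'(a')p''(a'').
\]
Given $C$, the test accepts with probability $\E\pay(f(x),f(y),f(z))$. In each of
the at most $q^3$ terms, replace the three factors one at a time by their
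approximations. All factors are $1$-bounded, so the acceptance probability is within
$3q^3\eta$ of
\begin{equation}\label{eq:model}
\E_{(x,y,z)\sim\mu_C^n}\pay\big(\tilde f_{v_1}(x),\tilde f_{v_2}(y),\tilde f_{v_3}(z)\big).
\end{equation}
The map $\Psi=\pay(\Phi_{v_1},\Phi_{v_2},\Phi_{v_3})$ sends $\C^{3k}$ to $[0,1]$, and
$\Psi/\sqrt q$ is Lipschitz. View the $3k$ characters and the $3k$ low-degree
functions as functions on $A_C^n$. This does not change degrees, norms or
influences. Choose $T$ and $\tau$ so that Theorem~\ref{thm:mixed} holds for every
$\mu_C$, with $m=3k$ and error $\eta/\sqrt q$. Then \eqref{eq:model} is within
$\eta$ of the corresponding expectation over the mixed space $(Z,Y)$ of $\mu_C^n$.

That expectation equals $\E\pay(p_{v_1},p_{v_2},p_{v_3})$. Indeed, the functions
belonging to $v_j$ depend only on position $j$. Their extensions to $(Z,Y)$ are
therefore obtained by evaluating the original functions at the $j$-th marginals of
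$Z$ and $Y$. By the third item of Lemma~\ref{lem:alg}, the three marginals of $Z$
have the joint law of $(Z_{v_1},Z_{v_2},Z_{v_3})$. The three marginals of $Y$ have
the joint law of $(Y_{v_1},Y_{v_2},Y_{v_3})$, because both triples are Gaussian and
the SDP constraints equate their means and covariances. In both models the linear
part is independent of the Gaussian part.

Finally, $\E\pay(p_{v_1},p_{v_2},p_{v_3})$ is the probability that the random
assignment satisfies $C$. Its weighted average over $C$ is at most
$\val(\Upsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove the first item. Given $\eps\in(0,1)$, take an accepted instance
with $\val(\Upsilon)\le\alpha_{\calP}+\eps/2$, and let $\eta=\eps/(8q^3)$. Choose $k$
by Lemma~\ref{lem:reg}, then $T$ by Theorem~\ref{thm:sound}, then $d$ by
Lemma~\ref{lem:reg}, and then $\tau$ by Theorem~\ref{thm:sound}. The test has
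completeness $1$, and it accepts $(\eta,k,T,d,\tau)$-quasirandom functions with
probability at most $\alpha_{\calP}+\eps$.

Moreover, with these parameters \emph{every} function has a decomposition, by
Lemma~\ref{lem:reg}. So if $F$ passes with probability greater than
$\alpha_{\calP}+\eps$, then some coordinate has influence greater than $\tau$ on
some $L_{v,j}$ in its decomposition. There are at most $2|\mathcal V|kd^3/\tau$ such
coordinates, a bound independent of $n$.
\end{proof}

\providecommand{\texorpdfstring}[2]{#1}
\end{document}
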